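\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\1{{\bf 1}}
\def\e{\mathrm{e}}
\def\d{\mathrm{d}}
\def\vep{\varepsilon}
\def\om{\omega}
\def\nab{\nabla}
\def\pa{\partial}
\def\E{\mathcal{E}}
\def\Z{\mathcal{Z}}
\newcommand{\ol}{\overline}
\newcommand{\step}[1]{\medskip\noindent{\it -- #1}\smallskip}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Sharp Thresholds for the Stability of the Identity Map]{Sharp Thresholds for the Stability of the Identity Map in Optimal Transportation}
\author{Claude}
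\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how rough a perturbation the identity map can withstand as an optimal transport.
For uniform densities on a $C^2$ domain, small $C^{1,\om}$ perturbations of the target preserve continuity if and only if $\om$ is a Dini modulus.
If the densities are also perturbed in $L^\infty$, continuity is preserved if and only if $\om$ is bounded by a power.
This second criterion needs no boundary smoothness: it holds on every bounded convex domain, and on $C^{1,\alpha}$ images of such domains, in all dimensions.
On the square, the Dini condition is not sufficient even for uniform densities.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ and $g$ be densities of equal mass on $\R^n$, $n\ge2$, that are bounded away from zero and infinity on bounded open sets $X$ and $Y$ and vanish elsewhere.
By Brenier's theorem \cite{B}, the problem
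\[
\min\bigg\{\int|x-T(x)|^2f(x)\,\d x : T_\#f=g\bigg\}
\]
has an a.e.\ unique solution, which is the gradient of a convex function.
If $f=\1_X$ and $g=\1_Y$, we speak of the transport from $X$ to $Y$.
A non-convex target can make $T$ discontinuous \cite{C1}.
Two groups of positive results are relevant here.

When $X$ and $Y$ are convex:
\begin{itemize}
\item[-] $T$ is a bi-H\"older homeomorphism of the closures (Caffarelli \cite{C2}).
\item[-] If $f$ and $g$ are continuous, every H\"older exponent $\beta<1$ is attained. This is due to Savin and Yu \cite{SY} for uniform planar densities, to Collins and Tong \cite{CT} for Dini densities, and to Chen, Li, and Wang \cite{CLiW} in general.
\end{itemize}
When $T$ is close to the identity, convexity can be traded for boundary regularity:
\begin{itemize}
\item[-] If the boundaries are $C^{1,\alpha}$ and the densities are uniformly close to $1$, then $T\in C^{0,\beta}$ up to the boundary (Jhaveri \cite{J}, after Chen and Figalli \cite{CF} for $C^2$ boundaries).
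\item[-] If, in addition, the densities are constant or H\"older continuous, then $T\in C^{1,\alpha}$ (Miura and Otto \cite{MO}; Cheng, Koch, and Xiao \cite{CKX}).
\end{itemize}
There are related results for $C^{1,1}$ perturbations of $C^{1,1}$ convex domains \cite{CLW} and for $C^{1,\alpha}$ perturbations of smooth planar transports \cite{RS}.
In the other direction, Jhaveri \cite{J} showed that an arbitrarily small Lipschitz perturbation of a square can produce a discontinuous transport.
These results leave open where stability is lost between $C^1$ and $C^{1,\alpha}$.
They also leave open whether the identity is stable on domains with corners, apart from planar right angles, for which an extension is indicated in \cite[Section~3]{J}.

In this paper, we address both questions.
Call the identity \emph{stable} under a class of perturbations if all sufficiently small ones have a continuous optimal transport.
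First, we consider regular domains.
\emph{On any bounded $C^2$ domain with uniform densities, the identity is stable under $C^{1,\om}$ perturbations of the target if and only if $\int_0^1\om(t)\,\d t/t<\infty$} (Theorems~\ref{thm:nonDini} and~\ref{thm:Dini}).
The positive half holds on $C^{1,\om}$ domains with $C^{0,\om}$ densities, and yields a $C^1$ diffeomorphism.

Second, we consider non-regular domains.
It is natural to expect that the Dini condition also suffices on every convex domain.
This is false: on the square, stability fails for $\om(t)=|\log t|^{-p}$ whenever $p<2$ (Theorem~\ref{thm:square}).
For densities that are only uniformly close to $1$, as in \cite{J}, we obtain a complete answer.
\emph{On any bounded domain that is locally a $C^{1,\alpha}$ image of a convex set, the identity is stable under $C^{1,\om}$ perturbations of the target together with $L^\infty$ perturbations of the densities if and only if $\om(t)\le Ct^{\alpha'}$ for some $\alpha'>0$} (Theorems~\ref{thm:nonHolder} and~\ref{thm:Holder}).
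The positive half gives every exponent $\beta<1$.
It rests on an $\vep$-regularity theorem whose only hypothesis on the shape of the domains is a bound on the volume missing from their local convex hulls (Theorem~\ref{thm:epsreg}).
The same theorem extends the H\"older estimates of \cite{CT,CLiW} to $C^{1,\alpha}$ perturbations of any pair of convex domains (Theorem~\ref{thm:pair}).
We do not determine the exact threshold for uniform densities in the presence of corners.

Several ideas are borrowed.
Our examples use the partial Legendre transform, as in \cite{J}, in the holomorphic form developed in \cite{RS}.
The proof of Theorem~\ref{thm:Dini} follows the scheme of reflection and affine iteration in \cite{CF,J} and, like \cite{GO,MO}, uses harmonic approximation; we obtain the approximation from the maximum principle.
The proof of Theorem~\ref{thm:epsreg} uses the monotone quantity of Collins and Tong \cite{CT} and a count of good and bad scales as in \cite{CLiW}.
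Those papers use Caffarelli's theory and blow-ups on convex domains.
We replace both by estimates along rays, which apply to transports not yet known to be continuous.

\section{Perturbations of Regular Domains}

We begin with conventions used throughout.
Domains are open and connected, and $x=(x',x_n)=(x_1,x'',x_n)$.
A \emph{modulus} is a continuous, concave, nondecreasing function $\om$ on $[0,\infty)$ vanishing only at $0$; thus $\om(t)/t$ is nonincreasing.
It is \emph{Dini} if $\int_0^1\om(t)\,\d t/t<\infty$, and \emph{H\"older} if $\om(t)\le Ct^\alpha$ on $[0,1]$ for some $\alpha>0$.
An \emph{$\vep$-small $C^{1,\om}$ perturbation} of $X$ is a set $\Phi(X)$ with $\|\Phi-\id\|_{C^{1,\om}(\R^n)}\le\vep\le1/2$.
A transport is \emph{discontinuous} if it does not agree a.e.\ with a continuous map on $X$.

Let $\pi$ be the optimal plan and $\Gamma$ its support, which projects onto $\ol X$ and $\ol Y$.
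We take the potential $u$ finite and superlinear on $\R^n$, so that its Legendre transform $v$ is finite too.
Then $u(x)+v(y)\ge x\cdot y$, with equality on $\Gamma$.
By \cite[Theorem~4.4 and Appendix]{M}, for $\pi$-a.e.\ $(x,y)$ the Alexandrov Hessians exist and
\begin{equation}\label{eq:ae}
y=\nab u(x),\qquad x=\nab v(y),\qquad D^2v(y)=D^2u(x)^{-1},\qquad \det D^2u(x)=f(x)/g(y).
\end{equation}
For $\det L>0$, the change of variables
\begin{equation}\label{eq:cov}
x=x_0+rL^{-T}\tilde x,\quad y=y_0+rL\tilde y,\quad
\tilde u=\frac{u-y_0\cdot(x-x_0)-c}{r^2},\quad \tilde v=\frac{v-x_0\cdot y+c}{r^2}
\end{equation}
gives the optimal transport problem for the densities $f/\det L$ and $g\det L$, which may be multiplied by a common constant.

Our positive results start from the following standard fact.

\begin{lemma}\label{lem:stab}
Suppose $X_0$ is connected, $X_k\subset X_0+B_{1/k}$, $Y_k\subset Y_0+B_{1/k}$, and $f_k\to f_0$, $g_k\to g_0$ in $L^1$.
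After adding constants, $\sup_{\ol X_k}|u_k-u_0|+\sup_{\ol Y_k}|v_k-v_0|\to0$.
In particular, if $f_0=g_0$, then $\sup_{\Gamma_k}|x-y|\to0$.
\end{lemma}

\begin{proof}
The function $\sup_{y\in\ol Y_k}(x\cdot y-v_k(y))$ is uniformly Lipschitz and agrees with $u_k$ on $\ol X_k$; extend $v_k$ similarly.
Along a subsequence, the normalized extensions converge locally uniformly to convex functions $u_\infty,v_\infty$, and $\pi_k$ converges weakly to a plan supported in $\pa u_\infty$.
By uniqueness, this plan is $\pi_0$.
As $X_0$ is connected, $u_\infty=u_0+c$ on $\ol X_0$, and then $v_\infty=v_0-c$ on $\ol Y_0$.
If $f_0=g_0$, take $u_0=v_0=|x|^2/2$ and use $u_k(x)+v_k(y)=x\cdot y$ on $\Gamma_k$.
\end{proof}

Our examples all use one criterion: a deep dent of small volume in the target forces a discontinuity.

\begin{lemma}\label{lem:crit}
There is $c_0=c_0(n)>0$ with the following property.
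Suppose $f\ge1/2$ on $B_1(2\e_n)\subset X$ and $2\e_n\notin\ol Y$.
Let $u_0$ be a bounded convex function on a bounded convex set containing $X$, with $|u_0-|x|^2/2|\le c_0$ on $B_1(2\e_n)$, and let $v_0$ be its Legendre transform.
If some plan $\tilde\pi$ from $f$ to $g$ satisfies
\begin{equation}\label{eq:gap}
\int\big(u_0(x)+v_0(y)-x\cdot y\big)\,\d\tilde\pi\le c_0,
\end{equation}
then the optimal transport is discontinuous.
\end{lemma}

\begin{proof}
The optimal plan minimizes the left side of \eqref{eq:gap}, so we may take $\tilde\pi=\pi$.
The integrand is nonnegative.
For $x\in B_{1/2}(2\e_n)$, it is at least $c_0^{1/2}|y-x|-\frac52c_0$, as we see from $v_0(y)\ge(x+h)\cdot y-u_0(x+h)$ with $|h|=c_0^{1/2}$ and $h$ pointing along $y-x$.
Hence $\|\nab u-x\|_{L^1(B_{1/2}(2\e_n))}\le Cc_0^{1/2}$.
By Poincar\'e's inequality and convexity, $u-|x|^2/2$ is uniformly close to a constant on $\ol B_{1/4}(2\e_n)$ if $c_0$ is small.
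So $u-2x_n$ has a local minimum in $B_{1/4}(2\e_n)$.
If $\nab u$ were continuous in $X$, then $2\e_n\in\nab u(X)\subset\ol Y$.
\end{proof}

Let $\Z:=\{|x'|<1,\ |x_n|<4\}$.
Fix a dent profile $\varphi\in C_c^\infty(\{|x'|<1\})$ with
\[
-1\le\varphi\le3=\varphi(0),\qquad \int\varphi=0,\qquad \int|\varphi|\le c_1,
\]
where $c_1=c_1(n)$ is a sufficiently small multiple of $c_0$.

\subsection{Non-Dini Perturbations}

\begin{theorem}\label{thm:nonDini}
Let $X\subset\R^n$ be a bounded $C^2$ domain and $\om$ a modulus that is not Dini.
For every $\vep>0$, there is an $\vep$-small $C^{1,\om}$ perturbation $Y$ of $X$, with $|Y|=|X|$, such that the transport from $X$ to $Y$ is discontinuous.
\end{theorem}

We first build a regular transport that is very eccentric at one boundary point.
In the coordinates that undo this eccentricity, a small perturbation of the target becomes a deep dent.

If $F$ is holomorphic and $F'=P+iQ$ with $P>0$, then the map
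\begin{equation}\label{eq:holo}
\big(\re F(z),x'',\im z\big)\longmapsto\big(\re z,x'',\im F(z)\big)
\end{equation}
has derivative $\frac1P\big(\begin{smallmatrix}1&Q\\Q&P^2+Q^2\end{smallmatrix}\big)$ in the variables $(x_1,x_n)$.
So, on any convex set where it is well defined, it is the gradient of a convex solution of $\det D^2u=1$.

\begin{lemma}\label{lem:dent}
Let $X\subset\Omega\subset\{x_n>0\}$, with $\Omega$ bounded and convex, and let $X$ be the epigraph of a $C^2$ function near $0\in\pa X$.
For small $\rho>0$, let $T_\rho=\nab u_\rho$, where $u_\rho$ is a smooth, bounded, convex solution of $\det D^2u_\rho=1$ in $\Omega$.
Suppose that, for $\im z>0$ and $(z,x'')$ in a fixed neighborhood of $0$, $T_\rho$ is given by \eqref{eq:holo} with
\[
F_\rho(0)=0\qquad\text{and}\qquad|F_\rho'(z)-\rho|\le C|z|.
\]
Suppose also that $Y_\rho:=T_\rho(X)$ is the epigraph of a function $\zeta_\rho$ in a fixed neighborhood of $0$.
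If $\om$ is not H\"older, then along a sequence $\rho\to0$ there are $o(1)$-small $C^{1,\om}$ perturbations $Y$ of $Y_\rho$, with $|Y|=|X|$, such that the transport from $X$ to $Y$ is discontinuous.
\end{lemma}

\begin{proof}
Obtain $Y$ by adding to $\zeta_\rho$ the function $\varphi_\rho(y'):=\rho^3\varphi(y_1/\rho^2,y''/\rho^{5/2})$.
This preserves volume, and is achieved by a vertical shear with a fixed cutoff in $y_n$.
Since $|\nab\varphi_\rho|\le C\rho^{1/2}$ and $|D^2\varphi_\rho|\le C\rho^{-2}$, the concavity of $\om$ gives $[\nab\varphi_\rho]_{C^{0,\om}}\le C\rho^{1/2}/\om(\rho^{5/2})$.
This tends to zero along a sequence.

Now pass to the variables
\[
x=(\rho^3\tilde x_1,\rho^{5/2}\tilde x'',\rho^2\tilde x_n),\qquad y=(\rho^2\tilde y_1,\rho^{5/2}\tilde y'',\rho^3\tilde y_n),
\]
which are of the form \eqref{eq:cov} with $\det L=1$, and drop the tildes.
As $\rho^{-3}F_\rho(\rho^2z)\to z$ in $C^1_{\rm loc}$, the maps $T_\rho$ and $T_\rho^{-1}$ converge to the identity on bounded sets, and we may assume that $u_\rho\to|x|^2/2$ there.
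The boundary of $X$, and so that of $Y_\rho$, converges locally uniformly to $\{x_n=0\}$.
Thus $B_1(2\e_n)\subset X$, $2\e_n\notin\ol Y$, and $Y$ differs from $Y_\rho$ only in $\Z$, on a set of measure at most $c_1$.

The Legendre transform $v_\rho$ of $u_\rho$ is nondecreasing in $y_n$ because $\Omega\subset\{x_n>0\}$.
Hence $v_\rho(y)\le v_\rho(y',4)\le C(n)$ on $\Z$.
Let $\tilde\pi$ follow $T_\rho$, except that the mass sent to $Y_\rho\setminus Y$ is redirected to $Y\setminus Y_\rho$.
The left side of \eqref{eq:gap} is then at most $C(n)c_1\le c_0$, and Lemma~\ref{lem:crit} applies.
\end{proof}

\begin{lemma}\label{lem:G}
Suppose $\Lambda\int_0^{r_0}\om(t)\,\d t/t>2$.
There is a function $G$, holomorphic near $\{\im z\ge0\}$ and real on the imaginary axis, such that $G(0)=1$ and, for $\im z\ge0$,
\begin{equation}\label{eq:G1}
|G(z)|\le\frac{r_0}{|r_0-iz|},\qquad|G'(z)|\le\frac{r_0}{|z|^2},\qquad|\im G(z)|+|z||G'(z)|\le6\Lambda\om(|z|).
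\end{equation}
Moreover, if $|z_1|\le|z_2|\le1$, then
\begin{equation}\label{eq:G2}
|\im G(z_1)-\im G(z_2)|+|z_1|^{1/2}|G(z_1)-G(z_2)|\le C\Lambda\om(|z_1-z_2|).
\end{equation}
\end{lemma}

\begin{proof}
Let $r_k:=2^{-k}r_0$, $m_0:=\om(r_0)$, and $m_k:=\om(r_k)-\om(r_{k-1})/2\ge0$.
Then $\sum m_k\ge\frac12\sum\om(r_k)>1/\Lambda$.
Choose finitely many $a_k\in[0,\Lambda m_k]$ with sum $1$, and set
\[
G(z):=\sum_ka_k\frac{r_k}{r_k-iz}.
\]
The first two bounds are immediate.
Let $t=|z|$.
The imaginary part of the $k$th fraction, and $t$ times its derivative, are bounded by $\min\{t/r_k,r_k/t\}$.
Also, $\sum_{r_k\ge t}m_k/r_k\le\om(t)/t$ by telescoping, and $\sum_{r_k<t}m_kr_k\le2t\om(t)$.
This gives the third bound.

If $|z_1-z_2|\le|z_2|/2$, then \eqref{eq:G2} follows by integrating $G'$ along the segment.
Otherwise, use the bound on $\im G$ for the first term.
For the second, integrate $G'$ along an arc and a ray to get $|G(z_1)-G(z_2)|\le C\Lambda\om(|z_2|)(1+\log(|z_2|/|z_1|))$.
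\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonDini}]
Touching $X$ with an enclosing ball, we may assume that $0\in\pa X$ and $\ol X\subset\{x_n\ge c|x|^2\}$.
Near $0$, write $X=\{x_n>\gamma(x')\}$.
As $\om$ is not Dini, Lemma~\ref{lem:G} applies with $\Lambda$ and $r_0$ as small as we like.
For $\rho\in(0,1)$, define $F$ by
\[
F'=1-(1-\rho)G,\qquad F(0)=0.
\]
Then $\rho\le P\le2$ and $|Q|\le1$, so \eqref{eq:holo} defines a map $T_\rho$ on $\{x_n\ge0\}$.
As $r_0\to0$, uniformly in $\rho$, $F(z)\to z$ uniformly on bounded sets and $T_\rho\to\id$ in $C^2_{\rm loc}(\{x_n>0\})$.

We examine $Y_\rho=T_\rho(X)$ in a fixed small neighborhood of $0$ in which $|\nab\gamma|\le1/2$.
The equation $\xi=\gamma(\re F(y_1+i\xi),y'')$ has a unique small solution $\xi(y')\ge0$.
Since $\im F$ increases with $\im z$, the set $Y_\rho$ is the epigraph of $\zeta(y'):=\im F(z)$, where $z=y_1+i\xi(y')$.
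Implicit differentiation gives
\[
\nab\zeta=Q\e_1+\frac{P}{1+Qq_1}(Pq_1,q''),\qquad q:=\nab\gamma(\re F(z),y''),
\]
with $P$ and $Q$ evaluated at $z$.
Both $z$ and $q$ are uniformly Lipschitz in $y'$, and $|q|\le C\xi^{1/2}\le C|z|^{1/2}$ thanks to the enclosing ball.
So, by \eqref{eq:G2}, $\nab\zeta$ has modulus of continuity $C\Lambda\om(t)+Ct$.
As $r_0\to0$, we have $\zeta\to\gamma$ uniformly, and hence in $C^1$.
Since $t/\om(t)\to0$ as $t\to0$, it follows that
\[
\|\zeta-\gamma\|_{C^{1,\om}}\le C\Lambda+o(1)\qquad\text{as }r_0\to0,\text{ uniformly in }\rho.
\]

Cut $T_\rho-\id$ off near the origin, and then correct the boundary there with a vertical shear.
This exhibits $Y_\rho$ as a $(C\Lambda+o(1))$-small $C^{1,\om}$ perturbation of $X$.
Fix $\Lambda$ and then $r_0$ small, and apply Lemma~\ref{lem:dent} with $\Omega$ a large half ball.
\end{proof}

\subsection{Dini Perturbations}

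The next theorem shows that Theorem~\ref{thm:nonDini} is sharp.

\begin{theorem}\label{thm:Dini}
Let $\om$ be a Dini modulus and $X\subset\R^n$ a bounded $C^{1,\om}$ domain.
There is $\vep>0$ such that, if $Y$ is an $\vep$-small $C^{1,\om}$ perturbation of $X$ and $\|f-1\|_{C^{0,\om}(\ol X)}+\|g-1\|_{C^{0,\om}(\ol Y)}\le\vep$, then the optimal transport is a $C^1$ diffeomorphism from $\ol X$ to $\ol Y$.
\end{theorem}

Say that the data are \emph{$(\eta,\delta)$-flat} if:
\begin{itemize}
\item[(i)] either $B_1\subset X\cap Y$ (the interior case), or $B_1\cap\{x_n>\delta\}\subset X\cap Y$ and $B_1\cap(X\cup Y)\subset\{x_n>-\delta\}$ (the boundary case);
\item[(ii)] $|f-1|\le\delta$ on $X\cap B_1$ and $|g-1|\le\delta$ on $Y\cap B_1$;
\item[(iii)] $|u-|x|^2/2|\le\eta$ on $\ol X\cap B_1$ and $|v-|y|^2/2|\le\eta$ on $\ol Y\cap B_1$;
\item[(iv)] $|x-y|\le1/4$ whenever $(x,y)\in\Gamma$ and $x$ or $y$ lies in $B_{3/4}$.
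\end{itemize}
Since $u(x)+v(y)=x\cdot y$ on $\Gamma$, the pairs in (iv) in fact satisfy
\begin{equation}\label{eq:disp}
|x-y|\le2\eta^{1/2}.
\end{equation}

\begin{lemma}\label{lem:onestep}
There are $\theta,\eta_*,C>0$, depending only on $n$, with the following property.
If the data are $(\eta,\delta)$-flat and $\eta+\delta\le\eta_*$, then there are a vector $b$ and a symmetric matrix $A$ with $\det A=1$ and $|b|+|A-\Id|\le C(\eta+\delta)$ such that, in the variables $x=\theta A^{-1}\tilde x$, $y=b+\theta A\tilde y$, conditions {\rm(iii)} and {\rm(iv)} hold with $\eta/2+C\delta$ in place of $\eta$.
In the boundary case, $b_n=0$ and $\e_n$ is an eigenvector of $A$.
\end{lemma}

\begin{proof}
We treat the boundary case. In the interior case, omit the reflection and the terms involving $x_n$ alone.

\step{Step 1: Two subharmonic functions.}

Let $U(x):=\sup\{x\cdot y-v(y):y\in\ol Y\cap B_1\}$.
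Then $U$ is $1$-Lipschitz, $U=u$ on $\ol X\cap B_{3/4}$, and $U+\delta x_n$ is nondecreasing in $x_n$.
So $U(x',|x_n|)+\delta|x_n|$ is convex.
By \eqref{eq:ae} and the arithmetic-geometric mean inequality, its Laplacian is at least $n(1-2\delta)$ in $B_{3/4}\cap\{|x_n|>\delta\}$.
Let $\phi$ be the even function with $\phi(0)=0$ and $\phi''=\1_{[-\delta,\delta]}$.
Then
\[
w(x):=U(x',|x_n|)+\delta|x_n|-\tfrac12|x|^2+\delta|x|^2+n\phi(x_n)
\]
is subharmonic in $B_{3/4}$ and even in $x_n$.
Define $w^*$ from $v$ in the same way.
We have $w=u-|x|^2/2+O(\delta)$ on $\ol X\cap B_{2/3}$, and likewise for $w^*$ on $\ol Y\cap B_{2/3}$.
Comparing $x$ with $\hat x:=(x',|x_n|+2\delta)\in X\cap Y$ and using $u(\hat x)+v(\hat x)\ge|\hat x|^2$, we find that
\begin{equation}\label{eq:lower}
|w|+|w^*|\le C(\eta+\delta)\qquad\text{and}\qquad w+w^*\ge-C\delta\qquad\text{in }B_{2/3}.
\end{equation}

\step{Step 2: Harmonic approximation.}

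For a.e.\ $x$, with $y=\nab u(x)$, we have $u(x)=x\cdot y-v(y)$ and $v(x)-v(y)\le\nab v(x)\cdot(x-y)$.
Hence
\[
u(x)+v(x)-|x|^2\le(\nab u(x)-x)\cdot(x-\nab v(x)).
\]
So $w+w^*\le|\nab w||\nab w^*|+C\delta$ a.e.\ in $B_{1/2}\cap\{|x_n|>\delta\}$, and the remaining strip has measure at most $C\delta$.
Caccioppoli's inequality and \eqref{eq:lower} give $\int_{B_{1/2}}(w+w^*)_+\le C(\eta^2+\delta)$.
By the mean value inequality, $w+w^*\le C(\eta^2+\delta)$ on $\ol B_{1/4}$.

Let $h$ be harmonic in $B_{1/4}$ and equal to $w$ on $\pa B_{1/4}$.
It is even in $x_n$.
By the maximum principle, $w\le h$ and $w^*\le-h+C(\eta^2+\delta)$.
Together with the second inequality in \eqref{eq:lower}, this gives
\begin{equation}\label{eq:harm}
|w-h|+|w^*+h|\le C(\eta^2+\delta)\qquad\text{in }B_{1/4}.
\end{equation}

\step{Step 3: A change of variables.}

Let $b:=\nab h(0)$ and $A:=\exp(D^2h(0)/2)$.
These have the stated properties because $h$ is harmonic, even, and bounded by $C(\eta+\delta)$.
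Take $c=h(0)$ in \eqref{eq:cov}.
By \eqref{eq:harm} and Taylor's theorem, (iii) holds in the new variables with error
\[
C\theta(\eta+\delta)+C\theta^{-2}(\eta^2+\delta).
\]
Choose $\theta$ and then $\eta_*$ small.
Condition (iv) follows from \eqref{eq:disp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Dini}]
We fix a small $r>0$ and then let $\vep$ be much smaller.
Put $\delta_k:=C\om(r\theta^k)$.
By the Dini condition, $\sum\delta_k\to0$ as $r\to0$.

\step{Step 1: Boundary points.}

Let $(x_0,y_0)\in\Gamma$ with $x_0\in\pa X$, and let $\bar y\in\pa Y$ be a point nearest to $y_0$.
Rotate so that the inner normal at $x_0$ is $\e_n$.
By Lemma~\ref{lem:stab}, $\bar y-x_0\to0$ and the inner normal to $Y$ at $\bar y$ tends to $\e_n$ as $\vep\to0$, uniformly in $x_0$.
Apply \eqref{eq:cov} with center $(x_0,\bar y)$.
For $L$, take the shear that fixes $\e_n$ and maps $\e_n^\perp$ onto the tangent plane at $\bar y$, multiplied by the constant that makes $(\det L)^2=f(x_0)/g(\bar y)$.
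In the new variables, both boundaries are tangent to $\{x_n=0\}$ at $0$, $f(0)=g(0)=1$, $(0,y_0)\in\Gamma$, and
\begin{equation}\label{eq:near}
|y_0|\le2\dist(y_0,\pa Y).
\end{equation}
By Lemma~\ref{lem:stab}, the data are $(\eta_0,\delta_0)$-flat, where $\eta_0\to0$ as $\vep\to0$.

Let $\eta_{k+1}:=\eta_k/2+C\delta_k$, so that $\sum(\eta_k+\delta_k)$ is as small as we like.
We claim that Lemma~\ref{lem:onestep} can be iterated to give variables
\[
x=\theta^kL_k^{-T}x^{(k)},\qquad y=b_k+\theta^kL_ky^{(k)}
\]
in which the data are $(\eta_k,\delta_k)$-flat.
Here $b_k\in\e_n^\perp$, $L_k$ has determinant one and preserves $\e_n^\perp$ and $\R\e_n$, and $|L_{k+1}-L_k|\le C(\eta_k+\delta_k)$.
In particular, $L_k$ stays close to $\Id$.
Assume the claim up to stage $k$.
Only (i) and (ii) need to be checked at stage $k+1$.
By (iv), $|y_0-b_j|\le\theta^j$ for $j=k,k+1$, and by (i), $\dist(b_k,\pa Y)\le\theta^k$.
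So \eqref{eq:near} gives $|y_0|\le4\theta^k$ and $|b_{k+1}|\le5\theta^k$.
The unit balls of stage $k+1$ therefore lie in $B_{C\theta^{k+1}}$, and (i) and (ii) follow from the $C^{1,\om}$ bounds on the boundaries and the $C^{0,\om}$ bounds on the densities.

It follows that $y_0=0$ and that $L_k$ converges to some $L_\infty$.
By \eqref{eq:disp}, every $(x,y)\in\Gamma$ with $|x|\le\theta^k/2$ satisfies $|y-L_kL_k^Tx|\le C\eta_k^{1/2}\theta^k$.
So $\Gamma$ is single valued and differentiable at $x_0$, with derivative $L_\infty L_\infty^T$ in these variables, and the remainder is uniform in $x_0$.

\step{Step 2: Interior points.}

Let $(x_1,y_1)\in\Gamma$ with $d:=\dist(x_1,\pa X)>0$.
If $d\le r/4$, let $x_0$ be a nearest boundary point and choose $k$ with $\theta^{k+1}<4d/r\le\theta^k$.
In the variables of stage $k$ at $x_0$, the ball $B_{\theta/16}(x_1)$ lies in $X\cap Y\cap B_{1/2}$.
Rescale it to $B_1$, and use a scalar $L=1+O(\delta_k)$ to arrange that $f(x_1)=g(y_1)=1$.
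The data are now $(C(\eta_k+\delta_k),C\delta_k)$-flat in the interior sense.
Iterate as before; (i) is automatic, and (ii) holds with $C\delta_{k+j}$ at stage $j$ because $|y_1-b_j|\le\theta^j$.
So $\Gamma$ is single valued and differentiable at $x_1$, and
\begin{equation}\label{eq:match}
|DT(x_1)-DT(x_0)|\le C\sum_{j\ge k}(\eta_j+\delta_j),
\end{equation}
which tends to zero with $d$.
If $d>r/4$, start the interior iteration in $B_{r/8}(x_1)$, using Lemma~\ref{lem:stab}.

The remainders are uniform on $\pa X$ and on compact subsets of $X$, so $DT$ is continuous on each of these sets.
By \eqref{eq:match}, $T\in C^1(\ol X)$.
Exchanging the roles of $X$ and $Y$ completes the proof.
\end{proof}

\section{Perturbations of Non-regular Domains}

We now allow corners and edges.
For a bounded open set $X$ and $\alpha\in(0,1]$, we measure the failure of convexity by
\[
\kappa_\alpha(X):=\sup_{x\in\ol X,\ r>0}\frac{|\conv(X\cap B_r(x))\setminus X|}{r^{n+\alpha}}.
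\]
Convex sets have $\kappa_\alpha=0$.
Finiteness of $\kappa_\alpha$ is a local property, and persists when $\alpha$ is decreased.

\begin{lemma}\label{lem:kappa}
If $|D\Phi-\Id|\le1/2$ on $\R^n$, then $\kappa_\alpha(\Phi(X))\le C(n)\big(\kappa_\alpha(X)+[D\Phi]_{C^{0,\alpha}}\big)$.
\end{lemma}

\begin{proof}
Let $z\in\ol X$ and $K:=\conv(X\cap B_{2r}(z))$.
Then $\Phi(X)\cap B_r(\Phi(z))\subset\Phi(K)$ and $|\Phi(K)\setminus\Phi(X)|\le C\kappa_\alpha(X)r^{n+\alpha}$.
Let $\Psi$ be the affine approximation of $\Phi$ at $z$ and $t:=\sup_K|\Phi-\Psi|$, so that $t\le Cr\min\{1,[D\Phi]_{C^{0,\alpha}}r^\alpha\}$.
The convex hull of $\Phi(K)$ lies within $t$ of $\Psi(K)$.
By degree theory, $\Phi(K)$ contains every point of $\Psi(K)$ at distance more than $t$ from $\pa\Psi(K)$.
So $\conv\Phi(K)\setminus\Phi(K)$ lies within $t$ of the boundary of a convex set of diameter at most $Cr$, and has measure at most $Cr^{n-1}t$.
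\end{proof}

Thus $\kappa_\alpha(X)<\infty$ whenever $X$ is locally a $C^{1,\alpha}$ image of a convex set.
This includes $C^{1,\alpha}$ domains, convex domains, and curvilinear polytopes with convex corners.

\subsection{Dini Perturbations of the Square}

Theorem~\ref{thm:Dini} fails in the presence of a single kind of corner, the right angle.
Tilting one side of a square makes the transport logarithmically eccentric near a vertex, and this amplifies any perturbation of the adjacent side.
The function $w\log w$ below is the one that serves as a barrier in \cite[Theorem~2.1]{J}.

\begin{theorem}\label{thm:square}
Let $X=(0,1)^n$, and suppose that
\[
\limsup_{r\to0}\ \log\frac1r\int_0^r\frac{\om(t)}t\,\d t=\infty.
\]
Then there are arbitrarily small $C^{1,\om}$ perturbations $Y$ of $X$, with $|Y|=|X|$, such that the transport from $X$ to $Y$ is discontinuous.
In particular, this holds for the Dini moduli equal to $|\log t|^{-p}$ near $0$ with $1<p<2$.
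\end{theorem}

\begin{proof}
Taking products with $(0,1)^{n-2}$, we may assume that $n=2$.
Fix a small $\vep>0$.
By hypothesis, there is $r\in(0,\vep)$ such that $\ell:=\vep\log(1/r)\ge1$ and Lemma~\ref{lem:G} applies with $r_0=r^3$ and $\Lambda=\vep\ell$.
On $W:=[0,2]^2\subset\mathbb C$, define $Z$ and $F$ by $Z(0)=F(0)=0$ and
\[
Z'(w)=1-\vep\log w,\qquad F'(w)=1-(1-\rho)G(J(w)),\qquad J(w):=\tfrac12(w-r^2/w),
\]
where $\rho\in(0,1)$.
Since $\im J\ge r\sin\arg w$, \eqref{eq:G1} gives $\re F'\ge\max\{\rho,\pi^{-1}\arg w\}$.
Also, $\re Z'\ge1/2$, $|\im Z'|=\vep\arg w$, and $|\im F'|\le1$.
Hence $\re(F'\ol{Z'})>0$.
For $|w-r|\ge r/2$, we have $|J|\ge c(|w|+r)^2/|w|$ and $|J'|\le C|J|/|w|$, so
\begin{equation}\label{eq:far}
|G\circ J|\le Cr|w|\qquad\text{and}\qquad|(G\circ J)'|\le Cr\qquad\text{if }|w-r|\ge r/2.
\end{equation}

The map $\Xi:=(\re F,\im Z)$ has Jacobian $\re(F'\ol{Z'})>0$.
As $Z'$ is real on the real axis and $F'$ is real on the imaginary axis, $\Xi$ maps each axis monotonically into itself.
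It is $C\vep$-close to the identity in $C^2(W\setminus B_{1/2})$.
So it is injective on $\pa W$, and hence a homeomorphism from $W$ onto a set containing $\ol X$.
On $X$, let
\[
T_\rho:=(\re Z,\im F)\circ\Xi^{-1}.
\]
Locally, this is \eqref{eq:holo} with $F$ regarded as a function of $z=Z(w)$, and $\re(F'/Z')>0$.
So $T_\rho$ is the gradient of a convex solution of $\det D^2u_\rho=1$ in $X$.

We check that the four sides of $Y_\rho:=T_\rho(X)$ are $C\vep$-close in $C^{1,\om}$ to those of $X$, uniformly in $\rho$.
The top and right sides are close in $C^2$.
The left side has slope $\d y_1/\d y_2=\pi\vep/(2F'(it))$, whose Lipschitz norm is at most $C\vep$ by \eqref{eq:far}.
The bottom side has slope $\im F'(t)/Z'(t)$ at $y_1=Z(t)$, and $Z'\ge1/2$.
For $|t-r|\ge r/2$, this slope has Lipschitz norm at most $Cr$ by \eqref{eq:far}.
For $|t-r|\le r/2$, the function $J$ is uniformly Lipschitz, $|J|\le Cr$, $Z'\ge\ell$, and $|Z''|\le2/r$.
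So, by \eqref{eq:G1} and \eqref{eq:G2}, the slope is bounded by $C\vep$, and its increment over a distance $s\le r$ is at most
\[
\frac{C\Lambda\om(s)}{\ell}+\frac{C\Lambda\om(r)}{\ell^2}\,\frac sr\le C\vep\om(s).
\]
Interpolate the parametrizations of opposite sides linearly, add the two interpolations, and subtract the bilinear interpolation of the vertices.
After extension to $\R^2$, this shows that $Y_\rho$ is a $C\vep$-small $C^{1,\om}$ perturbation of $X$.

Finally, $F'(r)/Z'(r)=\rho/(1+\ell)$, and $\om$ is not H\"older.
Translate the boundary points corresponding to $w=r$ to the origin, and apply Lemma~\ref{lem:dent} with $\Omega=X$ and $\rho/(1+\ell)$ in place of $\rho$.
\end{proof}

\subsection{Non-H\"older Perturbations}

If the densities may also vary, a power of eccentricity can be created at no cost to the boundary.

\begin{theorem}\label{thm:nonHolder}
Let $X\subset\R^n$ be a bounded Lipschitz domain with $\kappa_\alpha(X)<\infty$, and let $\om$ be a modulus that is not H\"older.
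For every $\vep>0$, there are an $\vep$-small $C^{1,\om}$ perturbation $Y$ of $X$ and densities with $\|f-\1_X\|_\infty+\|g-\1_Y\|_\infty\le\vep$ whose optimal transport is discontinuous.
\end{theorem}

\begin{proof}
\step{Step 1: A flat boundary point.}

Touching $\pa X$ with an interior ball, we may assume that $0\in\pa X$ and $X\supset\{x_n>C|x|^2\}$.
Suppose $z\in X$, $|z|=r$ is small, and $z_n=-tr$ with $t\ge8Cr$.
If $|x|<tr/4$, then $2x-z$ lies in the interior ball and in $B_{2r}$.
So $B_{tr/4}\subset\conv(X\cap B_{2r})$.
As $X$ is Lipschitz, $|B_{tr/4}\setminus X|\ge c(tr)^n$, and hence $t^n\le Cr^\alpha$.
With $\tau:=\alpha/n$, it follows that, for small $R$,
\begin{equation}\label{eq:slab}
B_R\cap\{x_n>CR^{1+\tau}\}\subset X\cap B_R\subset\{x_n>-CR^{1+\tau}\}.
\end{equation}

\step{Step 2: An eccentric potential.}

Let $A:=\diag(\mu,\dots,\mu,\mu^{1-n})$ with $\mu>1$ close to $1$.
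Using a radial cutoff, choose a smooth function $q$, even in $x_n$, with $q=|Ax|^2/2$ in $B_{1/2}$, $q=|x|^2/2$ outside $B_1$, and $|D^2q-\Id|\le C(\mu-1)$.
Let $q_0:=|x|^2/2$ and $E_k:=\{|A^kx|<4^{-k}\}$.
Obtain $q_{k+1}$ by replacing $q_k$ with $16^{-k}q(4^kA^kx)$ in $E_k$.
By induction, $q_k$ is smooth, convex, and even in $x_n$, equals $|A^kx|^2/2$ near $\ol E_k$, and satisfies $|\det D^2q_k-1|\le C(\mu-1)$.
Fix $\mu$ so that this bound is at most $\vep/2$ and $\mu^{n}\le2$.

For small $R$, let $m$ be the largest integer with $4^{m(n+2)}\le R^{-\tau/2}$, and set
\[
u_0(x):=R^2q_m(x/R),\qquad f:=\1_X\det D^2u_0,\qquad Y_0:=\nab u_0(X),\qquad\ell:=R4^{-m}/10.
\]
Then $(\nab u_0)_\#f=\1_{Y_0}$.
The map $\nab u_0$ is the identity outside $B_R$ and preserves $B_R\cap\{x_n>0\}$.
So \eqref{eq:slab} gives $|Y_0\triangle X|\le CR^{n+\tau}$.
In the variables $x=\ell A^{-m}\tilde x$ and $y=\ell A^m\tilde y$, the potential $u_0$ and its Legendre transform $v_0$ become $|\cdot|^2/2$ on $B_{10}$.

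\step{Step 3: The dent.}

The horizontal and vertical units of $\tilde y$ are $\ell_1:=\ell\mu^m$ and $\ell_2:=\ell\mu^{(1-n)m}$.
For small $R$ and some $c=c(\mu)>0$,
\[
R^2\le\ell_1\le R/10,\qquad R^{1+\tau}=o(\ell_2),\qquad\ell_2/\ell_1\le CR^c.
\]
Let $\chi\in C_c^\infty((-1,1))$ equal $1$ on $[-1/2,1/2]$, and set
\[
\Phi(y):=y+\ell_2\,\varphi(y'/\ell_1)\chi(y_n/\ell_1)\e_n,\qquad Y:=\Phi(X).
\]
Then $\|\Phi-\id\|_{C^{1,\om}}\le CR^c/\om(R^2)$, which tends to zero along a sequence $R\to0$.
By \eqref{eq:slab}, $|Y|=|X|$, the set $Y\triangle X$ lies in $\{\tilde y\in\Z\}$ and has measure at most $(c_1+o(1))\ell^n$, and the point $\tilde y=2\e_n$ is not in $\ol Y$.
Also, $\{\tilde x\in B_1(2\e_n)\}\subset X$.
Let $g=\1_Y$, except on $B_{R/10}(R\e_n/2)$, where we add a constant of size $O(R^\tau)$ to balance the masses.

Let $\tilde\pi$ follow $\nab u_0$, except that the negative part of $g-\1_{Y_0}$ is redirected to the positive part.
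All but $CR^{n+\tau}$ of this mass can be redirected within $\{\tilde y\in\Z\}$, where the integrand in \eqref{eq:gap} is at most $C(n)\ell^2$.
The rest is redirected within $B_R$, where the integrand is at most $2R^2$.
In the normalized variables, the left side of \eqref{eq:gap} is therefore at most
\[
C(n)(c_1+o(1))+CR^{n+2+\tau}\ell^{-n-2}\le C(n)c_1+o(1)\le c_0.
\]
Lemma~\ref{lem:crit} applies.
\end{proof}

\subsection{H\"older Perturbations}

Theorem~\ref{thm:nonHolder} is sharp on every domain to which it applies.
In fact, the perturbation need not be small in $C^{1,\alpha}$, or be given by a diffeomorphism.

\begin{theorem}\label{thm:Holder}
Let $X_0\subset\R^n$ be a bounded Lipschitz domain, $\alpha\in(0,1]$, $\beta\in(0,1)$, and $\Lambda>0$.
There is $\vep>0$ such that the following holds.
Let $X$ and $Y$ be open sets with
\[
\kappa_\alpha(X)+\kappa_\alpha(Y)\le\Lambda,\qquad X\cup Y\subset X_0+B_\vep,\qquad|X_0\setminus X|+|X_0\setminus Y|\le\vep,
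\]
and let $\|f-\1_X\|_\infty+\|g-\1_Y\|_\infty\le\vep$.
Then the optimal transport is a homeomorphism $T:\ol X\to\ol Y$, and $T$ and $T^{-1}$ are of class $C^{0,\beta}$.
\end{theorem}

By Lemma~\ref{lem:kappa}, this applies to all small $C^{1,\alpha}$ perturbations of $X_0$ when $\kappa_\alpha(X_0)<\infty$.
When $X_0$ is of class $C^{1,\alpha}$, we recover \cite[Theorem~2.4]{J}.
For convex domains, the reference map need not be the identity.

\begin{theorem}\label{thm:pair}
Let $X_0,Y_0\subset\R^n$ be bounded convex domains, and let $f_0,g_0$ be positive continuous functions on $\R^n$ with $\int_{X_0}f_0=\int_{Y_0}g_0$.
Given $\alpha\in(0,1]$ and $\beta\in(0,1)$, there is $\vep>0$ such that the conclusion of Theorem~\ref{thm:Holder} holds whenever $X$ and $Y$ are $\vep$-small $C^{1,\alpha}$ perturbations of $X_0$ and $Y_0$, $|f-f_0|\le\vep$ on $X$, and $|g-g_0|\le\vep$ on $Y$.
\end{theorem}

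Both theorems follow from a local one.
When $(0,0)\in\Gamma$, set
\[
\Gamma(s):=\{(x,y)\in\Gamma:x\cdot y<s\}\qquad\text{and}\qquad V(s):=\pi(\Gamma(s)).
\]
For convex domains and uniform densities, $s^{-n/2}V(s)$ is the monotone quantity of \cite{CT}.

\begin{theorem}\label{thm:epsreg}
Given $\alpha\in(0,1]$ and $\sigma\in(0,1/2)$, there is $\delta=\delta(n,\alpha,\sigma)>0$, and given also $N\ge1$, there are $\kappa,C>0$, such that the following holds.
Suppose $(0,0)\in\Gamma$, $1/N\le f\le N$ on $X$, $1/N\le g\le N$ on $Y$, and, for some $r_0\le N$,
\begin{itemize}
\item[(a)] $\Gamma(1)\subset B_{r_0}\times B_{r_0}$ and $V(1)\ge1/N$;
\item[(b)] $\sup f\le(1+\delta)\inf f$ on $X\cap B_{r_0}$ and $\sup g\le(1+\delta)\inf g$ on $Y\cap B_{r_0}$;
\item[(c)] $|\conv(X\cap B_r)\setminus X|+|\conv(Y\cap B_r)\setminus Y|\le\kappa r^{n+\alpha}$ for all $r\le r_0$.
\end{itemize}
Then
\begin{equation}\label{eq:main}
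|x|+|y|\le C(x\cdot y)^{1/2-\sigma}\qquad\forall(x,y)\in\Gamma(1).
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $\sigma\le\alpha/(2n+4)$.
Normalize $u(0)=v(0)=0$, so that $u,v\ge0$, and define $M$ by $M^{\sigma/2}=13n$.
In Steps 1 through 4, we study one block of levels $[s/M,s]$.
We suppose that $r\le r_0$, $V(s)>0$, and
\begin{equation}\label{eq:H}
\Gamma(s)\subset B_r\times B_r,\qquad N\big(|K\setminus X|+|K^*\setminus Y|\big)\le\delta M^{-n}V(s),
\end{equation}
where $K:=\conv(X\cap B_r)$ and $K^*:=\conv(Y\cap B_r)$.
Note that $0\in\ol K\cap\ol{K^*}$.

\step{Step 1: Two inequalities along rays.}

Let $\psi(x):=\min\{x\cdot y:y\in\pa u(x)\}$ and
\[
D(t):=\{x\in K:\psi(x)<t\},\qquad S(t):=\{x\in K:u(x)<t\},\qquad W(t):=|D(t)|.
\]
By convexity, $u(x)\le\psi(x)\le u(2x)$, and $\psi(\rho\e)/\rho$ is nondecreasing in $\rho$ for every unit vector $\e$.
Hence
\begin{equation}\label{eq:DS}
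\tfrac12S(t)\subset D(t)\subset S(t)\qquad\text{and}\qquad W(\tau t)\ge\tau^nW(t)\quad\forall\tau\in(0,1].
\end{equation}
Moreover, the positive level sets of $\psi$ are null, so $V$ is continuous on $(0,\infty)$.

Where $\psi>0$, let $\lambda(x):=(D^2u(x)x\cdot x)/\psi(x)\ge0$.
On almost every ray, the monotone function $\rho\mapsto\psi(\rho\e)$ has derivative $(1+\lambda)\psi/\rho$ almost everywhere.
Let $\varrho(t)$ be the radial extent of $D(t)$ along this ray; then $\rho\le\varrho(\psi(\rho\e))$ at points of $K$ where $\psi>0$.
Change variables from $\rho$ to $t=\psi$, discarding the singular part of $\d\psi$, and integrate over $\e$.
For every Borel function $h\ge0$, this gives
\begin{equation}\label{eq:ray1}
\int_{K\cap\{\psi>0\}}h(\psi)(1+\lambda)\,\d x\le n\int_0^\infty h(t)W(t)\,\frac{\d t}t.
\end{equation}

Next, on the interval $(\varrho(s/M),\varrho(s))$, we have $s/M\le\psi<s$.
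There, the derivative of $\rho^n\psi^{-n/2}$ has nonpositive singular part and absolutely continuous part $\frac n2\rho^{n-1}\psi^{-n/2}(1-\lambda)$.
So
\[
\varrho(s)^n-M^{n/2}\varrho(s/M)^n\le\frac n2M^{n/2}\int_{\varrho(s/M)}^{\varrho(s)}(1-\lambda)_+\,\rho^{n-1}\,\d\rho.
\]
Integrating over $\e$, we find that
\begin{equation}\label{eq:ray2}
\big|D(s)\setminus M^{1/2}D(s/M)\big|\le\frac12M^{n/2}\int_{D(s)\setminus D(s/M)}(1-\lambda)_+\,\d x.
\end{equation}

\step{Step 2: Almost monotonicity.}

Let $a:=\inf_{X\cap B_r}f$ and $t\in[s/M,s]$.
By \eqref{eq:H}, $V(t)=\int_{D(t)}f\le(1+\delta)aW(t)$.
Combining this at $t=s$ with \eqref{eq:H} and \eqref{eq:DS}, we get
\begin{equation}\label{eq:VW}
|K\setminus X|\le2\delta W(t)\qquad\text{and}\qquad(1-2\delta)aW(t)\le V(t)\le(1+\delta)aW(t).
\end{equation}
Let $\mathcal A:=\Gamma(s)\setminus\Gamma(s/M)$.
Taking $h=\1_{[s/M,s)}/V$ in \eqref{eq:ray1} yields, for $\delta\le1/5$,
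\[
\int_{\mathcal A}\frac{1+\lambda}{V(x\cdot y)}\,\d\pi\le n(1+5\delta)\log M.
\]
The same inequality holds for $\lambda^*:=(D^2v(y)y\cdot y)/(x\cdot y)$.
By \eqref{eq:ae} and the Cauchy--Schwarz inequality, $\lambda\lambda^*\ge1$, and so $2+\lambda+\lambda^*\ge4+(1-\lambda)_+^2$.
Since $V$ is continuous, $\int_{\mathcal A}\d\pi/V(x\cdot y)=\log(V(s)/V(s/M))$.
Adding the two inequalities, we obtain
\begin{equation}\label{eq:E}
\frac1{4V(s)}\int_{\mathcal A}(1-\lambda)_+^2\,\d\pi\le\E:=\frac n2(1+5\delta)\log M-\log\frac{V(s)}{V(s/M)}.
\end{equation}
In particular, $\E\ge0$.

\step{Step 3: Shrinking on good blocks.}

We claim that there is $\E_0=\E_0(n,M)>0$ such that, if $\delta\le\E_0$, then
\begin{equation}\label{eq:good}
\E\le\E_0\quad\Longrightarrow\quad\Gamma(s/M)\subset B_{r'}\times B_{r'},\qquad r':=13nM^{-1/2}r=M^{(\sigma-1)/2}r.
\end{equation}
Let $D':=M^{1/2}D(s/M)$.
In \eqref{eq:ray2}, bound the integrand by $1$ on $K\setminus X$, and use \eqref{eq:E} and the Cauchy--Schwarz inequality on $X$.
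With \eqref{eq:VW}, this gives $|D(s)\setminus D'|\le C(\E^{1/2}+\delta)W(s)$, where $C=C(n,M)$.
Also, by \eqref{eq:DS}, \eqref{eq:VW}, and the definition of $\E$,
\[
M^{-n/2}W(s)\le|D'|\le(1+5\delta)\exp(\E)W(s).
\]
As $D(s)\subset B_r$, we deduce that $|D'\setminus B_r|\le2^{-n}|D'|/3$ if $\E_0$ is small.
The convex set $S':=\frac12M^{1/2}S(s/M)$ satisfies $S'\subset D'\subset2S'$, and so $|S'\setminus B_r|\le|S'|/3$.

If $S'$ contained a point $z$ with $|z|\ge6nr$, then $\frac1{2n}z+(1-\frac1{2n})(S'\cap B_r)$ would be a subset of $S'\setminus B_r$ of measure greater than $|S'|/3$.
Hence $S(s/M)\subset B_{12nM^{-1/2}r}$.
If $(x,y)\in\Gamma(s/M)$, then $x\in\ol K$ and $u(x)\le x\cdot y<s/M$, so $x\in\ol{S(s/M)}$.
Since $\E$ is symmetric in $X$ and $Y$, the same bound holds for $y$.
This proves \eqref{eq:good}.

\step{Step 4: An upper bound on the mass.}

Let $t=s/M$.
By John's lemma, $S(t)$ contains an ellipsoid $z+E$, with $E$ centered at $0$ and $|E|\ge n^{-n}W(t)$.
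Since $0\le u<t$ on $z+E$, the gradient of $u$ maps $z+\frac12E$ into $2tE^\circ$, where $E^\circ$ is the polar of $E$.
By \eqref{eq:VW}, $X$ occupies at least half of $z+\frac12E$ when $\delta$ is small.
The transport condition gives $N^{-1}2^{-n-1}|E|\le N(2t)^n|B_1|^2/|E|$.
Therefore,
\begin{equation}\label{eq:upper}
V(s/M)\le C(n)N^2(s/M)^{n/2}.
\end{equation}

\step{Step 5: Iteration.}

Fix $\delta$ small enough for the previous steps and such that
\[
5n\delta\le\sigma\qquad\text{and}\qquad5n\delta\log M\le\sigma\E_0.
\]
Let $s_j:=M^{-j}$.
We show by induction that \eqref{eq:H} holds for $(s,r)=(s_j,r_j)$, where $r_{j+1}:=M^{(\sigma-1)/2}r_j$ if the $j$th block has $\E_j\le\E_0$, and $r_{j+1}:=r_j$ otherwise.
For $j=0$, this follows from (a) and (c) if $\kappa$ is small.

Suppose it holds for all $i<j$.
Then $\Gamma(s_j)\subset B_{r_j}\times B_{r_j}$ by \eqref{eq:good}.
Summing the definition of $\E_i$ and using (a) and \eqref{eq:upper}, we get
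\[
0\le\sum_{i<j}\E_i=\frac n2(1+5\delta)j\log M+\log\frac{V(s_j)}{V(1)}\le C+\sigma\E_0j,
\]
where, from now on, $C=C(n,\sigma,N)$.
The left inequality gives $V(s_j)\ge N^{-1}s_j^{n/2+\sigma}$.
The right one shows that at most $C+\sigma j$ of these blocks have $\E_i>\E_0$.
So
\[
r_j\le CM^{-j(1-\sigma)^2/2}\le Cs_j^{1/2-\sigma}.
\]
Since $(n+\alpha)(1/2-\sigma)\ge n/2+\sigma$, hypothesis (c) bounds the volume in \eqref{eq:H} by
\[
\kappa r_j^{n+\alpha}\le C\kappa s_j^{n/2+\sigma}\le C\kappa V(s_j).
\]
This closes the induction if $\kappa$ is small, independently of $j$.
Finally, the inclusions $\Gamma(s_j)\subset B_{r_j}\times B_{r_j}$ and the bound on $r_j$ imply \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:Holder} and~\ref{thm:pair}]
Choose $\sigma$ with $(1-2\sigma)/(1+2\sigma)=\beta$.
It is enough to find $s>0$ and $N$ such that Theorem~\ref{thm:epsreg} applies at every $(x_0,y_0)\in\Gamma$, after translating this point to the origin and dilating by $s^{-1/2}$.
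Indeed, if $(x,y)\in\Gamma$ and $(x-x_0)\cdot(y-y_0)<s$, then \eqref{eq:main} and the Cauchy--Schwarz inequality give
\[
|y-y_0|\le C|x-x_0|^\beta\qquad\text{and}\qquad|x-x_0|\le C|y-y_0|^\beta.
\]
For the remaining pairs, $|x-x_0|$ and $|y-y_0|$ are bounded below, and these inequalities are trivial.

In the setting of Theorem~\ref{thm:Holder}, let $r>0$ be small and $s=r^2$.
By Lemma~\ref{lem:stab}, $|x-y|\le r/4$ on $\Gamma$ once $\vep$ is small.
Then $(x-x_0)\cdot(y-y_0)<r^2$ implies that $|x-x_0|,|y-y_0|<2r$, and it holds whenever $|x-x_0|<r/2$.
As $X_0$ is Lipschitz, $|X\cap B_{r/2}(x_0)|\ge c(X_0)r^n$ for $\vep\ll r^n$.
So (a) holds after dilation with $r_0=2$ and $N=N(X_0)$.
Condition (c) holds if we first fix $r$ with $\Lambda r^\alpha\le\kappa$, and (b) holds for small $\vep$.

In the setting of Theorem~\ref{thm:pair}, choose $\rho>0$ such that, for small $\vep$, the inequalities in (b) hold on all balls of radius $\rho$.
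By \cite{C2}, the potentials $u_0$ and $v_0$ of the unperturbed problem are strictly convex on $\ol X_0$ and $\ol Y_0$.
Hence $(x-\bar x)\cdot(y-\bar y)>0$ for any two distinct points of the compact set
\[
\{(x,y)\in\ol X_0\times\ol Y_0:u_0(x)+v_0(y)=x\cdot y\}.
\]
By Lemma~\ref{lem:stab}, $\Gamma$ lies in any given neighborhood of this set when $\vep$ is small.
So there is $s>0$, independent of small $\vep$, such that $(x-x_0)\cdot(y-y_0)<s$ implies $|x-x_0|,|y-y_0|<\rho$ on $\Gamma$.
Conversely, this product is less than $s$ whenever $|x-x_0|<cs$, so the corresponding mass is bounded below independently of $\vep$.
Thus (a) and (b) hold with $r_0=\rho s^{-1/2}$ and some $N$ independent of $\vep$.
Lemma~\ref{lem:kappa} gives $\kappa_\alpha(X)+\kappa_\alpha(Y)\le C\vep$, and (c) follows for small $\vep$.
\end{proof}

\end{document}
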